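\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Geometric cycles and Einstein four-manifolds]{Geometric cycles in compact quotients of the bidisc and simply connected non-K\"ahler Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the product of two hyperbolic planes. We construct arithmetic uniform lattices $\Gamma$ acting on $X$ whose elements of finite order fix two families of widely separated geometric cycles, of positive and of negative self-intersection. The quotient $\Gamma\backslash X$ is a closed $4$-manifold with finite fundamental group, and we prove that it carries an Einstein metric of negative scalar curvature when the level of $\Gamma$ is large. This gives infinitely many closed simply connected Einstein $4$-manifolds which admit no complex structure and no symplectic structure, for either orientation. For the proof we determine the asymptotic behaviour of the K\"ahler--Einstein metric of the symmetrized bidisc and show that its Einstein operator has a spectral gap.
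\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a Riemannian symmetric space of non-compact type and $\Gamma$ a torsion-free uniform lattice of isometries of $X$. If an involutive isometry normalises $\Gamma$, its fixed point set projects to a closed totally geodesic submanifold of $\Gamma\backslash X$, called a special geometric cycle. Millson and Raghunathan \cite{mr} used congruence subgroups to control the relative position of the cycles of two rational involutions, and then detected these cycles by intersection numbers. Rohlfs and Schwermer \cite{rs} extended the method and isolated the orientability condition that it needs. Paul \cite{paul} carried it out for complex simple Lie groups and applied it to automorphic representations. We apply it here to the existence problem for Einstein metrics.

A metric $g$ is Einstein if $\Ric(g)=\lambda g$ for a constant $\lambda$; see \cite{besse}, \cite{survey}. Two basic questions about closed simply connected Einstein manifolds are the following.
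\begin{enumerate}
\item[(A)] Is there one with $\lambda<0$ which is not K\"ahler?
\item[(B)] Is there one of dimension $4$ which is diffeomorphic neither to $S^4$ nor to a complex surface?
\end{enumerate}
The theorem of Aubin and Yau \cite{aubin}, \cite{yau} gives many simply connected examples with $\lambda<0$, all K\"ahler. Non-K\"ahler examples with $\lambda<0$ come from locally symmetric spaces, from the Dehn fillings of Anderson \cite{anderson} and Bamler \cite{bamler}, and from the metrics of Fine and Premoselli \cite{fp} and of Hamenst\"adt and J\"ackel \cite{hj} on the branched covers of Gromov and Thurston \cite{gt}. All of these have infinite fundamental group. In dimension $4$, the non-K\"ahler metrics of Page and of Chen, LeBrun and Weber \cite{clw} have $\lambda>0$ and live on complex surfaces. To the best of our knowledge both questions have remained open. We answer both affirmatively.

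From now on $X=\Hy^2\times\Hy^2$. In \S\ref{lattices} we define an infinite set of \emph{admissible} powers $q$ of $13$, and for each of them a uniform lattice $\Gamma_q\subset O(2,2)$ containing reflections. Put $Y_q=\Gamma_q\backslash X$.

\begin{theorem}\label{th1}
For admissible $q$, the space $Y_q$ is a closed oriented smooth $4$-manifold with finite fundamental group. For either orientation, its universal cover $\tilde Y_q$ has $b^+>1$ and vanishing Seiberg--Witten invariants, and admits neither a symplectic nor a complex structure. As $q\to\infty$ we have $\chi(\tilde Y_q)\to\infty$ and $\sign(\tilde Y_q)/\chi(\tilde Y_q)\to0$.
\end{theorem}

This is proved in \S\ref{pf1}. Reflections in positive vectors and reflections in negative vectors give two kinds of special cycles, whose self-intersection numbers have opposite signs. Each kind excludes a symplectic structure for one of the two orientations. The same mechanism is familiar from quotients of complex surfaces by complex conjugation \cite{akbulut}. The finiteness of the fundamental group is a higher rank phenomenon, which goes back to Shvartsman \cite{shv} for Hilbert modular surfaces. It was used recently, for a different purpose, by Hu and Wu \cite{huwu}.

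\begin{theorem}\label{th2}
For every sufficiently large admissible $q$, the manifold $Y_q$ carries a smooth metric $g$ with $\Ric(g)=-g$. Consequently there are infinitely many homotopy types of closed simply connected Einstein $4$-manifolds of negative scalar curvature which admit no complex structure and no symplectic structure. Their holonomy group is $SO(4)$.
\end{theorem}

This is proved in \S\ref{pf2}. The product metric of $X$ descends to an Einstein metric on $Y_q$ with cone angle $\pi$ along the special cycles. Although $Y_q$ is not a complex manifold, a large tube around each cycle is complex, with the orientation depending on the kind of the cycle. On each tube we replace the product metric by the K\"ahler--Einstein metric of the symmetrized bidisc. We then perturb the result to an Einstein metric.

The plan of gluing a model along a totally geodesic submanifold with a wide collar is due to Fine and Premoselli \cite{fp}. The use of an error which is small in $L^2$ follows \cite{hj}. K\"ahler--Einstein models of cohomogeneity one were used for branched covers of ball quotients by Guenancia and Hamenst\"adt \cite{gh}. In \cite{fp} and \cite{hj} the linearised equation is inverted by means of negative sectional curvature, which a closed simply connected manifold cannot have. We use instead a bound on the automorphic spectrum of $\Gamma_q$ away from the cycles, and an estimate for $\db$ near them (\S\ref{gaps}).

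\section{Involutions of the symmetric space of $O(2,2)$}\label{inv}

Let $\Hy^2$ have curvature $-1$ and let $g_0$ be the product metric on $X$, so that $\Ric(g_0)=-g_0$. The isometry group of $\Hy^2$ is $PGL_2(\R)$.

Give $M_2(\R)$ the quadratic form $Q=\det$, of signature $(2,2)$, and write $(x,y)$ for the bilinear form with $(x,x)=Q(x)$. To the point $(z,w)=(a\cdot i,b\cdot i)$ of $X$, where $a,b\in SL_2(\R)$, attach the Euclidean norm
\[ \|x\|^2_{z,w}=\tfrac12\tr({}^t y\,y),\qquad y=a^{-1}xb .\]
This identifies $X$ with the space of majorants of $Q$, and $|(x,x')|\le\|x\|_{z,w}\|x'\|_{z,w}$. The group $O(2,2)$ acts on $X$ with kernel $\{\pm1\}$ and preserves its orientation. Its identity component acts as $PSL_2(\R)\times PSL_2(\R)$.

Let $Q(e)=\pm1$. Then $e$ is also an isometry of $\Hy^2$, which preserves the orientation exactly when $Q(e)=1$. We have
\begin{equation}\label{major}
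\|e\|_{z,w}^2=\cosh d(z,e\cdot w)=1+2t_e(z,w),\qquad t_e(z,w):=\sinh^2\tfrac12 d(z,e\cdot w).
\end{equation}
Let $r_e(x)=x-2(x,e)e/Q(e)$ be the reflection in $e$. When $e$ is the identity matrix, $-r_e$ sends a matrix to its adjugate, so $r_e$ acts on $X$ as $\sigma(z,w)=(w,z)$. In general the isometry
\[ \iota_e:X\longrightarrow X,\qquad \iota_e(z,w)=(z,e\cdot w), \]
carries $r_e$ to $\sigma$, the fixed point set $D_e$ of $r_e$ to the diagonal $D$, and $t_e$ to the function $t=\sinh^2\frac12d(z,w)$. It preserves the orientation of $X$ if $Q(e)=1$ and reverses it if $Q(e)=-1$.

Now regard $\Hy^2$ as the unit disc. Then
\[ t=\frac{|z-w|^2}{(1-|z|^2)(1-|w|^2)} .\]
The map $\pi(z,w)=(z+w,zw)$ identifies $X/\sigma$ with a bounded pseudoconvex domain $\Omega\subset\C^2$, the symmetrized bidisc. The diagonal action of $PSL_2(\R)$ descends to a proper holomorphic action on $\Omega$, whose orbits are the level sets of $t$. The word \emph{invariant} will refer to this action. The curve $C=\pi(D)$ is smooth, with equation $(z-w)^2=0$. Hence its conormal bundle is equivariantly isomorphic to $K_C^2$, where $K_C$ is the canonical bundle of $C$. The metric $g_0$ descends to $\Omega\setminus C$.

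\section{Arithmetic uniform lattices of $O(2,2)$}\label{lattices}

\subsection{Square roots of $-1$}

\begin{lemma}\label{roots}
Let $q=13^j$, $j\ge2$.
\begin{enumerate}
\item[(i)] There are integers $a,b$ with $a^2-2b^2=-1$ and $q\mid b$.
\item[(ii)] For infinitely many $j$, every integer $m$ with $m^2\equiv-1\pmod{q^2}$ satisfies $|m|\ge q^2/338$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The number $239+169\sqrt2$ has norm $-1$. Take $a+b\sqrt2$ to be its $13^j$-th power.

(ii) Let $m_j$ be the least positive solution modulo $13^{2j}$. All solutions are congruent to $\pm m_j$. The sequence $m_j$ is non-decreasing and unbounded, so $m_j>m_{j-1}$ for infinitely many $j$. For such $j$ the congruence $m_j\equiv\pm m_{j-1}\pmod{13^{2j-2}}$ gives $2m_j\ge13^{2j-2}$.
\end{proof}

We call $q$ \emph{admissible} if it has the property in (ii). From now on $q$ is admissible, and we put
\[ T=q^2/1000 .\]
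Note that $T>28$ and $1+2T<q^2/338$.

\subsection{Construction of the lattices}
Let $\Lambda=\Z^4$, with standard basis $e_1,\dots,e_4$ and quadratic form
\[ Q(x)=x_1^2-2x_2^2+3x_3^2-15x_4^2 .\]
Fix an isometry of $\Lambda\otimes\R$ with $(M_2(\R),\det)$. The binary forms $x_1^2-2x_2^2$ and $x_3^2-5x_4^2$ are anisotropic modulo $3$, so $Q$ is anisotropic over $\Q$. By reduction theory \cite{borel}, $O(\Lambda)$ acts cocompactly on $X$, the vectors $e\in\Lambda$ with $Q(e)=\pm1$ fall into finitely many orbits, and the stabiliser of such a vector acts cocompactly on $D_e$. The discriminant of $Q$ is $90$. Therefore $\mathrm{Spin}(Q)$ is obtained by restriction of scalars from the norm one group of a quaternion algebra over $\Q(\sqrt{10})$, and its arithmetic subgroups are irreducible lattices in $SL_2(\R)\times SL_2(\R)$.

Let $\Lambda^*$ be the dual lattice, and let $\sn$ be the spinor norm, with values in $\Q^\times/(\Q^\times)^2$ and normalised by $\sn(r_e)=Q(e)$. The group
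\[ \Gamma=\{\gamma\in O(\Lambda):\ \gamma\text{ is trivial on }\Lambda^*/\Lambda,\ \ \sn(\gamma)=\pm1\} \]
has finite index in the finitely generated group $O(\Lambda)$. Define
\begin{align*}
\Gamma_q^0&=\{\gamma\in\Gamma:\gamma\equiv1\bmod q\},\qquad \Gamma_q=\Gamma_q^0\rtimes\langle r_{e_1}\rangle,\\
R_q&=\{e\in\Z e_1+q\Lambda:\ Q(e)=\pm1\}.
\end{align*}
The group $\Gamma_q^0$ is torsion-free by Minkowski's lemma. Since $-1\notin\Gamma_q$, the action of $\Gamma_q$ on $X$ is effective. The inverse image of $\Gamma_q$ in the rational points of $\mathrm{Spin}(Q)$ is a congruence subgroup.

\begin{proposition}\label{torsion}
The non-trivial elements of finite order in $\Gamma_q$ are exactly the reflections $r_e$ with $e\in R_q$. Both signs of $Q(e)$ occur.
\end{proposition}

\begin{proof}
If $e\in R_q$, then $r_e\in\Gamma$ and $r_e\equiv r_{e_1}$ modulo $q$. Conversely, let $\gamma\ne1$ have finite order. Then $\gamma\notin\Gamma_q^0$ and $\gamma^2=1$. Its trace is congruent to $2$ modulo $q$, hence equal to $2$. So $\gamma=r_e$ for a primitive vector $e\in\Lambda$. As $(\Lambda^*,e)=\Z$ and $\gamma$ is trivial on $\Lambda^*/\Lambda$, the integer $Q(e)$ divides $2$. The condition on the spinor norm gives $Q(e)=\pm1$. Finally $r_{e_1}e\equiv\gamma e=-e$ modulo $q$, so $e\in\Z e_1+q\Lambda$.

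The vectors $e_1$ and $ae_1+be_2$, with $a,b$ from Lemma \ref{roots}(i), belong to $R_q$ and have norms $1$ and $-1$.
\end{proof}

\section{Special cycles in the manifolds $Y_q$}

We shall use the following known results.

\begin{theorem}\label{pi1}
\textup{(i) (\cite{armstrong})} If a group acts properly discontinuously on a simply connected manifold, the fundamental group of the orbit space is the quotient of the group by the subgroup generated by the elements having a fixed point.

\textup{(ii) (\cite[Ch.~IV]{margulis})} An infinite normal subgroup of an irreducible lattice in $PSL_2(\R)\times PSL_2(\R)$ has finite index.
\end{theorem}

\begin{theorem}\label{sw}
Let $N$ be a closed oriented $4$-manifold with $b^+>1$.

\textup{(i) (\cite{km}, \cite{mst})} If $N$ contains a closed connected oriented embedded surface $\Sigma$ of genus $p\ge1$ with $\Sigma\cdot\Sigma>2p-2$, then all Seiberg--Witten invariants of $N$ vanish.

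\textup{(ii) (\cite{taubes})} If $N$ has a symplectic form inducing its orientation, then one of these invariants is non-zero.
\end{theorem}

\subsection{Position and size of the cycles}
For $e\in R_q$ put
\[ N_e=\{t_e<T\}\subset X,\qquad \Delta_e=\{\gamma\in\Gamma_q^0:\gamma e=e\},\qquad \Sigma_e=\Delta_e\backslash D_e .\]

\begin{lemma}\label{disjoint}
If $e,e'\in R_q$ and $e'\ne\pm e$, then $N_e\cap N_{e'}=\emptyset$. The stabiliser of $N_e$ in $\Gamma_q$ is $\Delta_e\times\langle r_e\rangle$.
\end{lemma}

\begin{proof}
Write $e=me_1+qf$ and $e'=m'e_1+qf'$, with $f,f'\in\Lambda$ orthogonal to $e_1$. Then
\[ (e,e')^2\equiv m^2m'^2\equiv Q(e)Q(e')\pmod{q^2}.\]
If $Q(e)Q(e')=-1$, then $|(e,e')|\ge q^2/338$, because $q$ is admissible. If $Q(e)Q(e')=1$, then $(e,e')\equiv\pm1\pmod{q^2}$. The equality $(e,e')=\pm1$ would make the rational plane spanned by $e,e'$ degenerate, which is impossible for an anisotropic form. So $|(e,e')|\ge q^2-1$.

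On the other hand, a common point of $N_e$ and $N_{e'}$ would give $|(e,e')|<1+2T<q^2/338$ by \eqref{major}. This proves the first assertion. An element stabilising $N_e$ therefore sends $e$ to $\pm e$. Reduction modulo $q$ shows that the sign is $+$ exactly on $\Gamma_q^0$.
\end{proof}

Thus the surfaces $\Sigma_e$ give finitely many disjoint special cycles in the closed manifold $M_q=\Gamma_q^0\backslash X$. Let $A_q$ be their total area for the metrics of curvature $-1$.

\begin{lemma}\label{area}
$A_q=O(q^3)$.
\end{lemma}

\begin{proof}
Let $f$ represent one of the finitely many $\Gamma$-orbits of vectors of norm $\pm1$ in $\Lambda$. The stabiliser of $f$ in $\Gamma$ is cocompact on $D_f$. So the contribution of $R_q\cap\Gamma f$ to $A_q$ is at most a constant times the number of cosets $\gamma\in\Gamma_q^0\backslash\Gamma$ with $\gamma f\in R_q$. These cosets inject into $O(\Lambda/q\Lambda)$. The image of $R_q$ modulo $q$ consists of vectors $me_1$ with $m^2=\pm1$, so it has at most four elements. Hence the number of cosets is at most four times the order of the stabiliser of $e_1$ in $O(\Lambda/q\Lambda)$. That stabiliser is the orthogonal group of a ternary form which is unimodular at $13$, and its order is $O(q^3)$.
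\end{proof}

\subsection{Orientability of the cycles}
The next lemma takes the place of the orientation condition in \cite{rs} and \cite{paul}.

\begin{lemma}\label{orient}
The map $\iota_e$ carries $\Delta_e$ to a torsion-free uniform lattice in the diagonal subgroup $PSL_2(\R)$. In particular $\Sigma_e$ is a closed orientable surface of genus $p_e\ge2$.
\end{lemma}

\begin{proof}
Let $\delta\in\Del_{}$ be an element of $\Delta_e$. It has determinant $1$, since $\delta\equiv1$ modulo $q$. Work over $\Z_3$, where $3\Lambda\subset3\Lambda^*\subset\Lambda$. The action of $\delta$ on $3\Lambda^*/3\Lambda$ is trivial. Its action on the plane $\Lambda/3\Lambda^*$ therefore has determinant $1$, and it fixes the non-zero image of $e$. So $\delta$ is unipotent modulo $3$, and $\delta^{3^n}\to1$ in the $3$-adic topology. It follows that $\sn(\delta)=\sn(\delta^{3^n})$ is a square in $\Q_3$. As $-1$ is not such a square, $\sn(\delta)=1$.

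Hence $\delta$ lies in the identity component of $O(2,2)$ and acts through $PSL_2(\R)\times PSL_2(\R)$. So does $\iota_e\delta\iota_e^{-1}$, which is diagonal because it commutes with $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}\label{pf1}
By Proposition \ref{torsion}, $\Gamma_q$ acts freely outside the surfaces $D_e$. By Lemmas \ref{disjoint} and \ref{orient}, the map $\pi\circ\iota_e$ identifies the image of $N_e$ in $Y_q$ with
\begin{equation}\label{tube}
U_e=\Delta_e\backslash\{t<T\}\subset\Delta_e\backslash\Omega .
\end{equation}
These identifications make $Y_q$ a closed oriented smooth manifold. The map $M_q\to Y_q$ is a double cover branched along the union $B$ of the cycles $\Sigma_e$. The conormal bundle of $\Sigma_e$ in $U_e$ is the square of its canonical bundle. The complex orientation of $U_e$ agrees with that of $Y_q$ exactly when $Q(e)=1$. Therefore
\begin{equation}\label{self}
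\Sigma_e\cdot\Sigma_e=-Q(e)(4p_e-4)\quad\text{in }Y_q .
\end{equation}

The reflections in two independent vectors of $R_q$ have no common fixed point, so they generate an infinite group. Thus the normal subgroup of $\Gamma_q$ generated by all reflections is infinite. By Theorem \ref{pi1} it has finite index, and $\pi_1(Y_q)$ is finite.

Put $n=A_q/4\pi=\sum(p_e-1)$, the sum being over the components of $B$. Then $n\ge2$. For fixed $w$, the disc $\{z:t(z,w)<\tau\}$ has area $4\pi\tau$. Hence
\begin{equation}\label{vol}
\mathrm{vol}_{g_0}\Big(\bigcup_e U_e\cap\{t<\tau\}\Big)=2\pi\tau A_q\qquad(0<\tau\le T).
\end{equation}
The Chern--Weil formulas give $\chi(M_q)=\mathrm{vol}(M_q)/4\pi^2\ge4Tn$ and $\sign(M_q)=0$. For the branched double cover we have $\chi(M_q)=2\chi(Y_q)-\chi(B)$ and $\sign(M_q)=2\sign(Y_q)-\frac12B\cdot B$; see \cite{hirz}. So
\[ \chi(Y_q)\ge(2T-1)n,\qquad |\sign(Y_q)|\le n .\]
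Both invariants are multiplicative in finite covers. This proves the two limits in the theorem, and it shows that $b^\pm(\tilde Y_q)=\frac12(\chi-2\pm\sign)>1$.

Formula \eqref{self} also holds for each component of the inverse image of $\Sigma_e$ in $\tilde Y_q$, with $p_e$ replaced by the genus of that component. Both signs of $Q(e)$ occur. So, for either orientation, $\tilde Y_q$ contains a surface of genus $p\ge2$ and self-intersection $4p-4>2p-2$. By Theorem \ref{sw} the Seiberg--Witten invariants vanish and there is no symplectic form. A simply connected compact complex surface is K\"ahler \cite[Ch.~IV]{bhpv}, so there is no complex structure either. \qed

\section{Einstein metrics on the manifolds $Y_q$}

The Einstein operator of a metric $g$ acts on symmetric $2$-tensors by
\[ L_gh=\nabla^*\nabla h-2\mathring{R}h, \]
where $\mathring R$ is the usual action of the curvature tensor, with $\mathring Rg=\Ric(g)$. We write $L_g\ge c$ if $\langle L_gh,h\rangle\ge c\|h\|^2$ for all smooth $h$ of compact support. Norms and inner products without a subscript are those of $L^2$. We need three further known results.

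\begin{theorem}[\cite{koiso}, {\cite[12.92--12.93]{besse}}]\label{koiso}
Let $g$ be K\"ahler with $\Ric(g)=-g$. Then $L_g$ preserves the splitting of symmetric $2$-tensors into Hermitian and skew-Hermitian parts. On Hermitian tensors, viewed as real $(1,1)$-forms, it equals $dd^*+d^*d+2$. On skew-Hermitian tensors, viewed as $(0,1)$-forms with values in the holomorphic tangent bundle, it equals $2(\db\db^*+\db^*\db)$.
\end{theorem}

\begin{theorem}[\cite{mokyau}]\label{ke}
A bounded pseudoconvex domain in $\C^2$ has a unique complete K\"ahler metric $g$ with $\Ric(g)=-g$. A holomorphic map from $(X,g_0)$ to this domain does not increase the volume form.
\end{theorem}

\begin{theorem}[\cite{jl}, \cite{gj}]\label{selberg}
Let $\Gamma'\subset G=PSL_2(\R)\times PSL_2(\R)$ be the image of a congruence subgroup of the norm one group of a totally indefinite quaternion division algebra over a real quadratic field. Let $\pi_1\otimes\pi_2$ be a non-trivial irreducible constituent of $L^2(\Gamma'\backslash G)$. If one of the factors is spherical, its Laplace eigenvalue is at least $3/16$.
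\end{theorem}

\subsection{Perturbation of almost Einstein metrics}
The following form of the inverse function theorem is of a standard kind; compare \cite{anderson}, \cite{hj}.

\begin{proposition}\label{perturb}
Let $(N_j,g_j)$ be closed Riemannian $4$-manifolds such that
\begin{enumerate}
\item[(a)] the injectivity radii have a positive lower bound, and the curvature and each of its covariant derivatives are bounded independently of $j$;
\item[(b)] $\|\Ric(g_j)+g_j\|_{H^3}\to0$;
\item[(c)] $L_{g_j}\ge c$ for some $c>0$ independent of $j$.
\end{enumerate}
Then, for large $j$, $N_j$ has a smooth metric $g$ with $\Ric(g)=-g$.
\end{proposition}

\begin{proof}
We omit the index $j$. By (a), the embedding $H^5\subset C^{2,1/2}$, the algebra property of $H^3$ and the elliptic estimate $\|h\|_{H^5}\le C(\|L_gh\|_{H^3}+\|h\|)$ hold with uniform constants. By (c), the self-adjoint elliptic operator $L_g:H^5\to H^3$ has a uniformly bounded inverse.

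Let $\beta_gh=\delta_gh+\frac12d\tr_gh$ be the Bianchi operator, and put
\[ \Phi(h)=\Ric(g+h)+(g+h)+\delta^*_{g+h}\beta_gh .\]
This is a smooth map from a ball of fixed radius in $H^5$ to $H^3$, with $\|\Phi'(h)-\Phi'(0)\|\le C\|h\|_{H^5}$. Writing $S=\Ric(g)+g$, we have
\[ \Phi(0)=S,\qquad \Phi'(0)h=\tfrac12L_gh+\tfrac12(S\circ h+h\circ S).\]
By (b), $\Phi'(0)$ has a uniformly bounded inverse for large $j$. The contraction principle, applied to $h\mapsto h-\Phi'(0)^{-1}\Phi(h)$, gives a zero $h$ of $\Phi$ with $\|h\|_{H^5}\le C\|S\|_{H^3}$. It is smooth by elliptic regularity.

For large $j$ the metric $g'=g+h$ has negative Ricci curvature. Put $\xi=\beta_gh$ and apply $\beta_{g'}$ to the equation $\Phi(h)=0$. The Bianchi identity gives
\[ 0=2\beta_{g'}\delta^*_{g'}\xi=\big(\nabla^*\nabla-\Ric(g')\big)\xi .\]
Hence $\xi=0$, and $\Ric(g')=-g'$.
\end{proof}

\subsection{The K\"ahler--Einstein metric of the symmetrized bidisc}
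Let $g_\Omega$ be the metric of Theorem \ref{ke} on $\Omega$. It is invariant, by uniqueness. Let $\omega$ and $\omega_0$ be the K\"ahler forms of $g_\Omega$ and $g_0$. On $\Omega\setminus C$ put $x=\log t$. The two formulas for $t$ in \S\ref{inv} give
\begin{equation}\label{logt}
i\partial\db x=\tfrac12\omega_0,\qquad |dx|_{g_0}^2=2(1+t)/t .
\end{equation}
Let $f$ be a function of $t$, let a prime denote $d/dt$, and put $v=tf'/2$. Then $i\partial\db f=v\,\omega_0+2tv'\,i\partial x\wedge\db x$. The eigenvalues of this form relative to $\omega_0$ are
\begin{equation}\label{eigen}
v\qquad\text{and}\qquad v+2(1+t)v' .
\end{equation}
The second belongs to the complex line spanned by the gradient of $t$. Their product is $((1+t)v^2)'$.

\begin{proposition}\label{decay}
For every $k\ge0$ we have $|\nabla^k(g_\Omega-g_0)|\le C_k\,t^{-3/2}$ on $\{t\ge1\}$, where the norm and the connection are those of $g_0$.
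\end{proposition}

\begin{proof}
The function $\varphi=\log(\omega^2/\omega_0^2)$ depends only on $t$, and $\varphi\le0$ by Theorem \ref{ke}. Both metrics have Einstein constant $-1$, so $\omega=\omega_0+i\partial\db\varphi$. Put $p=\exp\varphi$ and $u=1+t\varphi'/2$. By \eqref{eigen}, the eigenvalues of $\omega$ are $u>0$ and $p/u$, and
\begin{equation}\label{ode}
(1+t)(u^2)'=p-u^2,\qquad tp'=2(u-1)p .
\end{equation}

We first show that $u\ge1$. Suppose not. Since $p\le1$, and $p$ decreases strictly where $u<1$, there is $t_1$ with $\kappa:=\max(u(t_1)^2,p(t_1))<1$. By \eqref{ode}, for all $t\ge t_1$ the function $p$ decreases and $u^2\le\kappa$. Hence $p=O(t^{-\epsilon})$ with $\epsilon=2(1-\sqrt\kappa)>0$. Moreover
\[ (1+t)u^2\ge\int_{t_1}^tp\ \ge\ (t-t_1)p ,\]
so $p/u=O(p^{1/2})=O(t^{-\epsilon/2})$. A gradient line of $t$ leaves every compact subset of $\Omega$. Its $g_\Omega$-length beyond $t_1$ is at most a constant times $\int_{t_1}^\infty(p/u)^{1/2}\,dt/t$, which is finite. This contradicts completeness.

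So $u\ge1$, and $p$ increases to a limit $p_\infty\le1$. From $((1+t)u^2)'=p$ we get $u^2\to p_\infty$. Therefore $p_\infty=1$. The functions $a=u^2-1$ and $b=-\varphi$ are non-negative and tend to $0$. By \eqref{ode},
\[ \frac{da}{dx}=-\frac{t}{1+t}\big(a+1-\exp(-b)\big),\qquad \frac{db}{dx}=-2\big(\sqrt{1+a}-1\big).\]
For large $t$ it follows that
\[ \frac{d}{dx}\Big(a+\frac35b\Big)=-(1+o(1))\Big(\frac85a+b\Big)\le-\frac32\Big(a+\frac35b\Big).\]
Thus $a,b=O(t^{-3/2})$. Differentiating the system gives the same bound for all their derivatives with respect to $x$. In the hyperboloid model $1+2t$ is bilinear in $(z,w)$, so $|\nabla^kt|\le C_k(1+t)$. Hence the covariant derivatives of $x$ of positive order are bounded on $\{t\ge1\}$. The assertion follows from $\omega-\omega_0=i\partial\db\varphi$.
\end{proof}

\subsection{Spectral gaps for the Einstein operator}\label{gaps}

\begin{proposition}\label{gapX}
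Let $\Gamma'$ be a torsion-free lattice as in Theorem \ref{selberg}. Then $L_{g_0}\ge3/16$ on $\Gamma'\backslash X$.
\end{proposition}

\begin{proof}
Write $g_0=g_1+g_2$ and $\nabla=\nabla_1+\nabla_2$ according to the two factors. There is a parallel orthogonal decomposition
\[ h=f_1g_1+f_2g_2+m+h_1+h_2 ,\]
where $m$ is the mixed part and $h_i$ is a trace-free tensor along the $i$-th factor. On these five summands $\mathring R$ acts by $-1,-1,0,1,1$. For a section $s$ of the $k$-th power of the canonical bundle of the $i$-th factor, the Bochner formula along that factor gives $\|\nabla_is\|^2\ge|k|\,\|s\|^2$. This is unchanged on twisting by a bundle coming from the other factor. Hence $L_{g_0}\ge2$ on the first three summands, and
\[ \langle L_{g_0}h_1,h_1\rangle=\|\nabla_1h_1\|^2-2\|h_1\|^2+\|\nabla_2h_1\|^2\ge\|\nabla_2h_1\|^2 .\]
View $h_1$ as a function on $\Gamma'\backslash G$. It transforms by a non-trivial character of the first rotation group and is fixed by the second. So it involves only non-trivial constituents $\pi_1\otimes\pi_2$ with $\pi_2$ spherical. By Theorem \ref{selberg}, $\|\nabla_2h_1\|^2\ge\frac3{16}\|h_1\|^2$. The same argument applies to $h_2$.
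\end{proof}

We turn to $\Omega$. Let $E$ be its holomorphic cotangent bundle. We do not compute the curvature of $g_\Omega$. Instead we put on $E$ an equivalent Hermitian metric with positive curvature.

\begin{lemma}\label{nakano}
The bundle $E$ has an invariant Hermitian metric which is uniformly equivalent to the one induced by $g_\Omega$ and is Nakano positive at every point.
\end{lemma}

\begin{proof}
Along $C$ there is an equivariant exact sequence
\[ 0\longrightarrow K_C^2\longrightarrow E|_C\longrightarrow K_C\longrightarrow0 .\]
The isotropy groups are compact, so it has an invariant smooth splitting. Declare the summands orthogonal and give them invariant metrics, which have positive curvature. Multiply the metric of $K_C^2$ by a small constant. The norm of the second fundamental form then becomes as small as we wish, so $E|_C$ has positive curvature on the curve $C$.

Extend this metric to an invariant metric $H$ on $E$ which on $\{t\ge1\}$ is induced by $g_0$. There $E$ is locally an orthogonal sum of two semipositive line bundles, so it is Nakano semipositive. The sets $\{t\le\tau\}$ are compact modulo $PSL_2(\R)$. Together with Proposition \ref{decay}, this shows that $H$ is uniformly equivalent to the metric induced by $g_\Omega$.

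Next we construct a bounded invariant plurisubharmonic function. The function
\[ f_0=\Big(\frac{t}{2+t}\Big)^2=\frac{|(z-w)^2|^2}{(2+2|zw|^2-|z+w|^2)^2} \]
is smooth on $\Omega$. At a point of $C$ its Levi form is semipositive with kernel $TC$. For $v_0=tf_0'/2$ we have $(1+t)v_0^2=4t^4(1+t)(2+t)^{-6}$, which has positive derivative for $0<t\le1$. Extend this function from $[0,1]$ to a smooth function $F$ with $F'>0$ on $(0,\infty)$ and $F=\sqrt{1+t}$ for large $t$. Put
\[ v=\Big(\frac{F}{1+t}\Big)^{1/2},\qquad f(t)=\int_0^t2v(\tau)\frac{d\tau}{\tau}.\]
Then $f=f_0$ for $t\le1$, and $f$ is bounded. By \eqref{eigen}, the eigenvalues of $i\partial\db f$ outside $C$ are $v$ and $F'/v$, which are positive.

The curvature of the metric $H\exp(-Af)$, regarded as a Hermitian form on $T\Omega\otimes E$, is
\[ \Theta_H+A\,i\partial\db f\otimes H \]
up to a positive factor. At a point of $C$ the second term is semipositive with kernel $TC\otimes E$, and $\Theta_H$ is positive definite on this kernel. So the sum is positive definite along $C$ for large $A$. By continuity and invariance it is positive definite on some set $\{t\le\tau\}$ with $\tau>0$, and this persists when $A$ increases. Increasing $A$ makes it positive definite on $\{\tau\le t\le1\}$. On $\{t\ge1\}$ it is positive definite because $\Theta_H\ge0$. As $f$ is bounded, $H\exp(-Af)$ is the required metric.
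\end{proof}

\begin{proposition}\label{gapO}
There is $c_\Omega>0$ such that $L_{g_\Omega}\ge c_\Omega$ on $\Delta\backslash\Omega$ for every torsion-free discrete subgroup $\Delta$ of $PSL_2(\R)$.
\end{proposition}

\begin{proof}
All the data below are invariant, so no constant depends on $\Delta$. The conjugate-linear Hodge star identifies $(0,1)$-forms with values in the tangent bundle with $(2,1)$-forms with values in $E$, and it intertwines the two Laplacians. By Theorem \ref{koiso} it is therefore enough to prove that
\begin{equation}\label{dbar}
\|\alpha\|^2\le C\big(\|\db\alpha\|^2+\|\db^*\alpha\|^2\big)
\end{equation}
for compactly supported $E$-valued $(2,1)$-forms $\alpha$.

First give $E$ the metric of Lemma \ref{nakano}, with curvature $\Theta$, keeping $g_\Omega$ on the base. We use a weight with bounded gradient, as in \cite{df}. Let $\psi$ be a smooth function of $t$, equal to $0$ for $t\le1/2$ and to $\log t$ for $t\ge1$. By \eqref{logt} and Proposition \ref{decay}, $d\psi$ and $i\partial\db\psi$ are bounded, and $i\partial\db\psi$ dominates a positive multiple of $\omega$ on $\{t\ge1\}$. On $\{t\le1\}$ the form $\Theta$ is uniformly positive. Hence there is $c_1>0$ such that, for all small $\epsilon>0$,
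\[ \Theta+\epsilon\,i\partial\db\psi\otimes\mathrm{Id}\ \ge\ c_1\epsilon\,\omega\otimes\mathrm{Id} \]
in the sense of Nakano. Multiply the metric of $E$ by $\exp(-\epsilon\psi)$, and apply the Bochner--Kodaira--Nakano inequality \cite[Ch.~VII]{demailly} to the form $\exp(\epsilon\psi/2)\alpha$. Since $d\psi$ is bounded, we obtain
\[ c_1\epsilon\|\alpha\|^2\le2\|\db\alpha\|^2+2\|\db^*\alpha\|^2+C_1\epsilon^2\|\alpha\|^2 ,\]
where the norms and the adjoint are the unweighted ones. A fixed small $\epsilon$ gives \eqref{dbar} for the metric of Lemma \ref{nakano}.

It remains to return to the metric induced by $g_\Omega$. The base is complete, so compactly supported forms are dense for the graph norm of $\db\oplus\db^*$ \cite[Ch.~VIII]{demailly}. Splitting $\alpha$ along $\ker\db\oplus(\ker\db)^\perp$, one sees that \eqref{dbar} is equivalent to the following two statements about square integrable $(2,1)$-forms:
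\begin{enumerate}
\item[(1)] if $\db\alpha=0$, then $\alpha=\db\xi$ for some $\xi$ with $\|\xi\|^2\le C\|\alpha\|^2$;
\item[(2)] if $\db\alpha\in L^2$, then $\db\alpha=\db\alpha'$ for some $\alpha'$ with $\|\alpha'\|^2\le C\|\db\alpha\|^2$.
\end{enumerate}
Neither statement involves the adjoint. Both therefore remain true, with another constant, for a uniformly equivalent metric on $E$. This proves \eqref{dbar} for $g_\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}\label{pf2}
Fix a smooth function $\eta:\R\to[0,1]$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$. Define a smooth metric $g_q$ on $Y_q$ as follows. Outside the tubes \eqref{tube} put $g_q=g_0$. On each tube put
\[ g_q=\eta(t/T)\,g_\Omega+\big(1-\eta(t/T)\big)\,g_0 .\]
The derivatives of $\eta(t/T)$ are bounded independently of $T$. So Proposition \ref{decay} gives
\begin{equation}\label{close}
|\nabla^k(g_q-g_0)|\le C_k\,t^{-3/2}\qquad(1\le t<T),
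\end{equation}
with constants independent of $q$. We check the hypotheses of Proposition \ref{perturb}.

(a) The curvature bounds follow from \eqref{close} and from the compactness of $\{t\le1\}$ modulo $PSL_2(\R)$. The principal congruence subgroup of level $13$ in $\Gamma$ is torsion-free and cocompact. Its non-trivial elements therefore move every point of $X$ by at least some $\epsilon_0>0$. If $\gamma\in\Gamma_q$ is neither trivial nor a reflection, then $\gamma^2$ is such an element, so $\gamma$ moves every point by at least $\epsilon_0/2$. Thus balls of a fixed radius in $Y_q$ are modelled either on balls of $(\Omega,g_\Omega)$ centred in $\{t\le2\}$, or on balls of $X$ with a metric uniformly equivalent to $g_0$ and with bounded derivatives. This bounds the injectivity radius from below.

(b) The tensor $\Ric(g_q)+g_q$ is supported in the parts $\{T/2\le t<T\}$ of the tubes. By \eqref{close}, it is $O(T^{-3/2})$ there, and so are its derivatives. By \eqref{vol} and Lemma \ref{area},
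\[ \|\Ric(g_q)+g_q\|_{H^3}^2\le C\,A_q\,T\cdot T^{-3}=O(q^3\cdot q^{-4})\longrightarrow0 .\]

(c) Put $\vartheta=\frac\pi2\,\eta(\log t/\log T)$ on the tubes, with $\vartheta=\pi/2$ on the cycles, and put $\vartheta=0$ outside the tubes. This is a smooth function, and $|d\vartheta|\le C/\log T$ by \eqref{logt}. For a symmetric $2$-tensor $h$ on $Y_q$ let $h'=(\sin\vartheta)h$ and $h''=(\cos\vartheta)h$. Then $\|h\|^2=\|h'\|^2+\|h''\|^2$ and
\begin{equation}\label{ims}
\langle L_{g_q}h,h\rangle=\langle L_{g_q}h',h'\rangle+\langle L_{g_q}h'',h''\rangle-\int_{Y_q}|d\vartheta|^2|h|^2 .
\end{equation}
The support of $h'$ lies in $\{t\le T^{3/4}\}$, where $g_q=g_\Omega$. Proposition \ref{gapO} gives
\[ \langle L_{g_q}h',h'\rangle\ge c_\Omega\|h'\|^2 .\]

The tensor $h''$ vanishes on $\{t\le T^{1/2}\}$. It therefore lifts to a smooth tensor on $\Gamma'\backslash X$, where $\Gamma'\subset\Gamma_q^0$ is the image of a congruence subgroup of $\mathrm{Spin}(Q)$. Lifting multiplies all integrals by the same number. So Proposition \ref{gapX} gives $\langle L_{g_0}h'',h''\rangle\ge\frac3{16}\|h''\|^2$ for the metric $g_0$. By \eqref{close}, the metrics $g_q$ and $g_0$ differ by $O(T^{-3/4})$ in $C^2$ on the support of $h''$. The corresponding quadratic forms thus differ by at most
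\[ CT^{-3/4}\big(\|\nabla h''\|^2+\|h''\|^2\big)\le CT^{-3/4}\big(\langle L_{g_0}h'',h''\rangle+3\|h''\|^2\big).\]
It follows that $\langle L_{g_q}h'',h''\rangle\ge\frac18\|h''\|^2$ for large $q$. Now \eqref{ims} shows that $L_{g_q}\ge\frac12\min(c_\Omega,\frac18)$ for large $q$.

By Proposition \ref{perturb}, $Y_q$ carries a metric with $\Ric(g)=-g$ for every large admissible $q$. Lift it to $\tilde Y_q$. By Theorem \ref{th1}, these manifolds are closed and simply connected, admit no complex or symplectic structure, and have unbounded Euler characteristic.

Finally, the holonomy group of $\tilde Y_q$ is a closed connected subgroup of $SO(4)$. A proper such subgroup preserves a complex structure or a non-zero vector. In the first case $\tilde Y_q$ would be K\"ahler. In the second there would be a parallel vector field, which is incompatible with $\Ric(g)=-g$. So the holonomy group is $SO(4)$. \qed

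\begin{remark}
(i) Question (A) also has a positive answer in every even dimension at least $8$. For $m\ge2$, a smooth hypersurface of degree $m+3$ in $\C P^{m+1}$ is simply connected and has a K\"ahler metric with $\Ric(g)=-g$. Its product with $\tilde Y_q$ is Einstein, and the holonomy group of the product preserves no complex structure. Our method says nothing about odd dimensions.

(ii) Both kinds of cycles are needed. If only positive vectors occurred, the reflections would all be holomorphic, and $\tilde Y_q$ would be a complex surface. In the situation of \cite{mr} one takes two commuting involutions and arranges for their cycles to meet. Here the reflections in a positive and a negative vector are congruent modulo $q$, and this keeps their cycles far apart.
\end{remark}

\end{document}
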